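\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{uniformization}[theorem]{Discrete Uniformization Theorem}
\newtheorem{distortion}[theorem]{Distortion Theorem}
\newtheorem{convergence}[theorem]{Convergence Theorem}
\newtheorem{riemann}[theorem]{Riemann Map Theorem}
\newtheorem{deformation}[theorem]{Deformation Theorem}
\newtheorem{pointwise}[theorem]{Pointwise Lemma}
\newtheorem{arealemma}[theorem]{Area Lemma}
\newtheorem{comparison}[theorem]{Energy Comparison Lemma}
\newtheorem{scalelemma}[theorem]{Scale Factor Lemma}
\newtheorem{green}[theorem]{Green Identity}
\newtheorem{concavity}[theorem]{Concavity Lemma}
\newtheorem{distancelemma}[theorem]{Distance Lemma}
\newtheorem{caccioppoli}[theorem]{Energy Bound Lemma}
\newtheorem{lengthlemma}[theorem]{Length Lemma}
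\newtheorem{disklemma}[theorem]{Disk Lemma}
\newtheorem{trianglelemma}[theorem]{Triangle Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Const}{\mathrm{Const}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\dist}{\mathrm{Dist}}
\newcommand{\Cl}{\mathrm{Cl}\,}
\newcommand{\R}{\mathbb{R}}

\title{Convergence of discrete uniformization\\ on arbitrary triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the nonlinear discrete complex analysis developed by F.~Luo, A.~Bobenko--U.~Pinkall--B.~Springborn, and X.~Gu--F.~Luo--J.~Sun--T.~Wu. In this theory every polyhedral surface has a discrete uniformization.

We prove that it converges to the classical uniformization along every sequence of geodesic triangulations of a closed Riemannian surface whose triangles shrink to points. The genus is arbitrary, and nothing is assumed about angles, vertex degrees, or ratios of edges. We also prove that the discrete Riemann map of a Jordan domain converges uniformly for arbitrary vertex sets.

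Both results follow from one inequality with an absolute constant: the mean conformal distortion of a discrete conformal map is bounded by a power of $h^2M$, where $h$ is the mesh and $M$ is the total change of curvature. The proof uses energy estimates on the surface formed by the hemispheres over the Delaunay triangles.
\end{abstract}

\section{Introduction}

Complex analysis has been discretized in two ways. The linear theory deals with discrete harmonic and analytic functions \cite{CS,Sk}. The nonlinear theory deals with maps, given by circle packings \cite{RS} or by discrete conformal changes of polyhedral metrics \cite{Luo,BPS,GLSW}. We consider maps of the latter kind. They have a complete uniformization theory \cite{GLSW,GGLSW,Sp} and are used in geometry processing \cite{GSC}. Their linearization is the cotangent laplacian of a Delaunay triangulation, which is studied in \cite[Section~5.1]{Sk}.

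A \emph{polyhedral surface} $P$ is a closed connected oriented surface glued from Euclidean triangles, together with the set $V$ of their vertices. The \emph{curvature} $K(v)$ at a vertex $v$ is $2\pi$ minus the total angle at $v$. The \emph{mesh} $h$ is the largest distance from a point of $P$ to $V$. A geodesic triangulation with the vertex set $V$ (loops and multiple edges are allowed) is \emph{Delaunay}, if $\alpha+\beta\le\pi$ for the two angles $\alpha,\beta$ opposite to each edge. Such a triangulation exists and is unique up to recutting inscribed polygons, and its circumradii do not exceed $h$ \cite{BS}.

On a Delaunay triangle with circumcenter $o$ and circumradius $R$ define the \emph{height}
\[
t(p):=\sqrt{R^2-|p-o|^2}.
\]
On an edge $ab$ we have $t(p)^2=|p-a|\,|p-b|$, so $t$ is continuous on $P$. We call its graph the \emph{dome} of $P$. The metric $(|dp|^2+dt^2)/t^2$ turns each triangle into an ideal hyperbolic triangle, and $P-V$ into a complete hyperbolic surface $X(P)$ of finite area.

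An orientation preserving homeomorphism $F\colon P\to P'$ is \emph{discrete conformal}, if it restricts to an isometry $X(P)\to X(P')$ \cite{BPS,GLSW}. For instance, such a map exists if $P$ and $P'$ have combinatorially equal Delaunay triangulations with edge lengths related by $\ell'_{ij}=e^{(u_i+u_j)/2}\ell_{ij}$ for some $u\colon V\to\R$. In general such scalings alternate with flips of edges.

The basic question, in either theory, is whether the discrete objects tend to the classical ones as the mesh tends to zero. Meshes met in applications can be very irregular, so one wants an answer that does not depend on their shape.

\subsection{Previous work}

In the linear theory M.~Skopenkov \cite{Sk} proved convergence on nondegenerate uniform orthogonal lattices, including those coming from Delaunay triangulations. His assumptions on the lattice were weakened by B.~Werness \cite{We} and removed by O.~Gurel-Gurevich--D.~Jerison--A.~Nachmias \cite{GJN}. For circle packings convergence was proved by B.~Rodin--D.~Sullivan \cite{RS} in the hexagonal case and by Z.-X.~He--O.~Schramm \cite{HS} for arbitrary combinatorics.

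For discrete conformal maps all the results known to us restrict the shape of the triangles. U.~B\"ucking \cite{Bu} treated triangular lattices. X.~Gu--F.~Luo--T.~Wu \cite{GLW}, T.~Wu--X.~Zhu \cite{WZ}, and Y.~Luo--T.~Wu--X.~Zhu \cite{LWZ} treated surfaces, assuming that the angles are bounded away from zero and that the triangulations are uniformly acute or uniformly Delaunay. Under these assumptions one also gets error estimates for the factors $u_i$; see also D.~Glickenstein--L.~Sidbury \cite{GS}. F.~Luo--J.~Sun--T.~Wu \cite{LSW} proved convergence to the Riemann map of a Jordan domain for specially chosen equilateral triangulations, and conjectured it for general equilateral ones. Equilateral approximations are the subject of the recent preprint by A.~Lin--C.~Liu \cite{LL}.

\subsection{Contributions}

We remove all the assumptions on the shape of the triangles. Our main result is that discrete uniformization converges to the classical one, in each genus, under a weak bound on the total curvature; see Convergence Theorem~\ref{th-convergence}. The bound holds automatically for geodesic triangulations; see Corollary~\ref{cor-geodesic}. For Jordan domains no bound is needed; see Riemann Map Theorem~\ref{th-riemann}. These are the counterparts of the theorems of \cite{HS} and \cite{GJN} for discrete conformal maps.

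The results follow from Distortion Theorem~\ref{th-distortion}, an estimate valid for every discrete conformal map. Its constant depends neither on the genus, nor on the number of vertices, nor on the geometry. We prove convergence of the maps and of the metrics, but not of the individual factors $u_i$.

\subsection{Statements}

Hereafter $\Const$ is a positive absolute constant, possibly different at different places, and $da$ is the area element of $P$. Suppose that the differential of an orientation preserving map $F$ has singular values $s_1\ge s_2$. Denote $|dF|:=s_1$ and $|\bar\partial F|:=(s_1-s_2)/2$.

\begin{distortion}\label{th-distortion}
Let $F\colon P\to P'$ be a discrete conformal map between polyhedral surfaces of area at most $1$, and let $h$ be the mesh of $P$. Take a compact set $Z\subset P$ and a number $\rho>0$. Denote by $M$ the sum of $|K(v)-K'(F(v))|$ over the vertices $v$ within distance $2\rho$ from $Z$, where $K'$ is the curvature of $P'$. Then
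\[
\int_Z|\bar\partial F|\,da\le\Const\cdot\left(h^2M+h^2/\rho^2\right)^{1/32}.
\]
In particular, for $Z=P$ the integral is at most $\Const\cdot(h^2M)^{1/32}$.
\end{distortion}

Let us recall the discrete uniformization. Take a closed hyperbolic surface $H$ with a finite set of vertices. Replace each Delaunay triangle, with sides $l_k$, by the Euclidean triangle with sides $2\sinh(l_k/2)$. We call the result the \emph{chord surface} of $H$. Fix also an equilateral triangle inscribed in the equator of the unit sphere. The following theorem is due to \cite{Ri} in genus $0$, to \cite{GLSW} in genus $1$, and to \cite{Fi,GGLSW} in higher genus; see \cite{BPS,Sp} for the relation between its different forms.

\begin{uniformization}\label{th-uniformization}
Each polyhedral surface $P$ has a discrete conformal map $F$ onto a polyhedral surface $P'$ of the following kind, unique up to isometry.
\begin{itemize}
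\item In genus $0$: the boundary of a convex polyhedron (possibly a doubled polygon) inscribed in the unit sphere. Three marked vertices of $P$ go to the vertices of the fixed equilateral triangle.
\item In genus $1$: a flat torus of area $1$.
\item In genus at least $2$: the chord surface of a hyperbolic surface.
\end{itemize}
\end{uniformization}

Let $S$ be a closed connected oriented surface with a smooth Riemannian metric or a polyhedral metric. Its \emph{uniformizing metric} is the conformal metric of constant curvature, normalized in the same way: round with three marked points, flat of area $1$, or of curvature $-1$. A sequence of polyhedral surfaces $P_n$ with meshes $h_n$ and curvatures $K_n$ \emph{approximates} $S$, if for $n\to\infty$:
\begin{itemize}
\item[(L)] there are orientation preserving homeomorphisms $\phi_n\colon S\to P_n$ with bi-Lipschitz constants tending to $1$;
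\item[(M)] $h_n\to0$ and $h_n^2\sum_v|K_n(v)|\to0$.
\end{itemize}
In genus $0$ we also require that the $\phi_n$-preimages of the three marked vertices tend to the three marked points of $S$.

\begin{convergence}\label{th-convergence}
Let $\{P_n\}$ approximate $S$, and let $F_n\colon P_n\to P_n'$ be the discrete uniformizations. Then the distance in $P_n'$ between $F_n\phi_n(x)$ and $F_n\phi_n(y)$ converges, uniformly in $x,y\in S$, to the distance between $x$ and $y$ in the uniformizing metric of $S$. In genus $0$ the maps $F_n\phi_n\colon S\to\R^3$ converge uniformly to the normalized conformal map of $S$ onto the sphere.
\end{convergence}

For example, one can take $P_n$ to be a fixed polyhedral surface with any finite sets of extra vertices which become dense. Another example is the following.

\begin{corollary}\label{cor-geodesic}
Let $S$ be smooth. Take any sequence of triangulations of $S$ by shortest geodesics such that the largest diameter of a triangle tends to zero. Replace each triangle by the Euclidean one with the same sides. Then the resulting polyhedral surfaces satisfy \textup{(L)} and \textup{(M)}. Hence their discrete uniformizations converge to the uniformization of $S$.
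\end{corollary}

Now take a simple polygon $\Omega$ with three marked boundary points, and a finite subset of $\Cl\Omega$ containing the corners and the marked points. Glue two copies of $\Omega$ along the boundary to get a polyhedral sphere. By \cite{GLSW} it has a discrete conformal map, unique up to scaling, onto a surface with curvature $4\pi/3$ at the marked points and $0$ at the other vertices. That surface is a doubled equilateral triangle. By the uniqueness, the map commutes with the reflections exchanging the two copies. Thus it restricts to a homeomorphism of $\Cl\Omega$ onto a fixed closed equilateral triangle $\Delta$. This is the \emph{discrete Riemann map} \cite{LSW}.

\begin{riemann}\label{th-riemann}
Let $\Omega$ be a Jordan domain with three marked boundary points, and let $f\colon\Cl\Omega\to\Delta$ be the Riemann map taking them to the corners. Let $\Omega_n$ be simple polygons such that $\partial\Omega_n\to\partial\Omega$ uniformly as parametrized curves and the marked points converge to those of $\Omega$. Choose any vertex sets such that the meshes tend to zero. Then the discrete Riemann maps $F_n$ converge to $f$ uniformly, that is, $F_n(z_n)\to f(z)$ whenever points $z_n\in\Cl\Omega_n$ tend to $z$.
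\end{riemann}

\subsection{Organization of the paper}

Section~\ref{sec-ideas} explains the method and lists the key lemmas. Section~\ref{sec-distortion} proves them and thereby Distortion Theorem~\ref{th-distortion}. Section~\ref{sec-convergence} contains the proofs of Theorems~\ref{th-convergence} and~\ref{th-riemann}. In Section~\ref{sec-applications} we prove Corollary~\ref{cor-geodesic} and pose some problems.

\section{Main ideas}\label{sec-ideas}

\subsection{The dome}

A discrete conformal map is not conformal, and on a thin triangle its distortion can be arbitrarily large. However, it induces an exactly conformal map between the two domes, because both domes are conformal to the same hyperbolic surface. So we work on the domes rather than on the triangles. The dome itself is classical: over a plane it is the boundary of a convex hull in hyperbolic space \cite{Ri,BPS}.

Identify $X(P)$ and $X(P')$ by means of $F$ and denote this surface by $X$. Throughout the paper we use the following notation:
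\begin{itemize}
\item $dA$, $\nabla$, $\Delta_X$, and $|\cdot|$ refer to the hyperbolic metric of $X$; integrals without a domain are taken over $X$;
\item $\nabla_{\!P}$ and $|\cdot|_P$ refer to the flat metric of $P$;
\item $t,t'$ are the heights for $P,P'$, and $\tau:=\ln t$, $\tau':=\ln t'$;
\item $\omega:=\tau'-\tau$, so that $e^\omega$ is the scale factor of the map between the domes;
\item $\kappa:=t/R$ on a Delaunay triangle of $P$ with circumradius $R$.
\end{itemize}
The area element of the dome is $t^2dA$, and $\kappa$ is the cosine of its angle with the horizontal plane. Hence for each tangent vector $\xi$
\begin{equation}\label{eq-dome}
|\xi|_P^2=t^2\left(|\xi|^2-d\tau(\xi)^2\right),\qquad
|\nabla\tau|^2=1-\kappa^2,\qquad da=\kappa t^2dA.
\end{equation}
In particular $|\nabla\omega|\le2$, and $|\nabla\chi|\le t|\nabla_{\!P}\chi|\le h|\nabla_{\!P}\chi|$ for any Lipschitz function $\chi$ on $P$.

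The Delaunay triangulations of $P$ and $P'$ cut each other into finitely many pieces. On each piece $F$ is an isometry between two Klein models, that is, a projective map between two closed circumdisks. Thus $F$ is bi-Lipschitz. Its distortion is controlled by the gradient of $\omega$.

\begin{pointwise}\label{l-pointwise}
Almost everywhere $|dF|\,da\le tt'\,dA$ and $|\bar\partial F|\,da\le tt'\sqrt{2|\nabla\omega|}\,dA$.
\end{pointwise}

\subsection{Energy estimates}

The dome over one thin triangle can have a much larger area than the triangle. For a Delaunay triangulation this does not happen in total.

\begin{arealemma}\label{l-area}
We have $\int t^2dA\le3\,\Area(P)$. If $\chi\ge0$ is a Lipschitz function on $P$ with $|\nabla_{\!P}\chi|\le\chi/(2h)$, then $\int\chi t^2dA\le6\int_P\chi\,da$.
\end{arealemma}

The same is true for the Dirichlet energy. For $\varphi\colon V\to\R$ denote by $I\varphi$ its extension which is affine on each Delaunay triangle. Put $c_{ij}:=(\cot\alpha+\cot\beta)/2\ge0$ for a Delaunay edge $ij$ with opposite angles $\alpha,\beta$. Sums over $ij$ are always over the Delaunay edges. It is well known that
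\[
\int_P|\nabla_{\!P}I\varphi|^2da=\sum_{ij}c_{ij}(\varphi_i-\varphi_j)^2,
\qquad \sum_{ij}c_{ij}\ell_{ij}^2=2\,\Area(P).
\]

\begin{comparison}\label{l-comparison}
We have $\int|\nabla I\varphi|^2dA\le2\sum_{ij}c_{ij}(\varphi_i-\varphi_j)^2$.
\end{comparison}

The main lemma says that $\omega$ is nearly constant at the scale of the triangles.

\begin{scalelemma}\label{l-scale}
Under the assumptions of Theorem~\ref{th-distortion} put $D:=h^2M+h^2/\rho^2$. Then
\[
\int_Z tt'|\nabla\omega|^2dA\le\Const\cdot D^{1/8}.
\]
\end{scalelemma}

To prove it we join $P$ to $P'$ by a path of discretely conformally equivalent surfaces. Along the path the derivative of $\ln t$ is a piecewise affine function, and its energy is governed by the change of curvature. Energy Comparison Lemma~\ref{l-comparison} transfers this bound to the fixed surface $X$. Thus we never need to know the shape of the intermediate triangulations. As in the linear theory \cite{Sk}, the only property of the weights $c_{ij}$ that matters is the Delaunay condition.

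\begin{proof}[Proof of Distortion Theorem~\ref{th-distortion} modulo the above lemmas]
By Area Lemma~\ref{l-area} we have $\int tt'dA\le3$. By Pointwise Lemma~\ref{l-pointwise}, the H\"older inequality, and Scale Factor Lemma~\ref{l-scale},
\[
\int_Z|\bar\partial F|\,da\le\sqrt2\left(\int tt'dA\right)^{3/4}\left(\int_Ztt'|\nabla\omega|^2dA\right)^{1/4}\le\Const\cdot D^{1/32}.
\]
For $Z=P$ let $\rho\to\infty$.
\end{proof}

The convergence theorems then follow by compactness. The inequality $|dF|\,da\le tt'dA$ and Area Lemma~\ref{l-area} give equicontinuity by the classical length--area argument \cite{Co}, whose discrete versions appear in \cite{RS,HS}. Distortion Theorem~\ref{th-distortion} shows that each limit is holomorphic.

\section{Distortion}\label{sec-distortion}

In this section we prove the four lemmas of Section~\ref{sec-ideas}.

\subsection{Pointwise estimates}

\begin{proof}[Proof of Pointwise Lemma~\ref{l-pointwise}]
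By \eqref{eq-dome} we have $|\xi|_P\ge\kappa t|\xi|$ and $|\xi|_{P'}\le t'|\xi|$. Hence $|dF|\le t'/(\kappa t)$, and the first inequality follows from $da=\kappa t^2dA$. Further,
\[
\left|\frac{|\xi|_{P'}}{t'}-\frac{|\xi|_P}{t}\right|
\le\sqrt{\left|d\tau(\xi)^2-d\tau'(\xi)^2\right|}
\le\sqrt{2|\nabla\omega|}\,|\xi|
\le\sqrt{2|\nabla\omega|}\,\frac{|\xi|_P}{\kappa t}.
\]
So both singular values of $dF$ differ from $t'/t$ by at most $\sqrt{2|\nabla\omega|}\,t'/(\kappa t)$. This gives the second inequality.
\end{proof}

\subsection{Green's Identity and Area Lemma}

Define a measure $\nu$ on the Delaunay edges of $P$ as follows. On an edge of Euclidean length $\ell$ with opposite angles $\alpha,\beta$ its density with respect to the hyperbolic length is $2t(\cos\alpha+\cos\beta)/\ell$. The measure is nonnegative by the Delaunay condition. It is finite, because the edge has mass $\pi(\cos\alpha+\cos\beta)$.

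\begin{green}\label{l-green}
For each bounded Lipschitz function $\zeta$ on $X$
\begin{equation}\label{eq-green}
\int\nabla\zeta\cdot\nabla\tau\,dA=\int\zeta\left(2-|\nabla\tau|^2\right)dA-\int\zeta\,d\nu.
\end{equation}
\end{green}

\begin{proof}
The dome over a triangle lies in a totally geodesic plane of the upper half-space. On such a plane $1/t$ is the restriction of a linear function in the hyperboloid model; see also~\eqref{eq-height} below. So $\Delta_X(1/t)=2/t$, that is, $\Delta_X\tau=|\nabla\tau|^2-2$.

The dome over a side with opposite angle $\alpha$ is a vertical semicircle of radius $\ell/2=R\sin\alpha$. Its plane is at the signed distance $R\cos\alpha$ from the center of the hemisphere. Hence the outward Euclidean unit conormal at height $t$ has the vertical component $-2t\cos\alpha/\ell$. This number is also the outward hyperbolic normal derivative of $\tau$.

Now cut off the cusps by horocycles, integrate by parts on each triangle, and sum up. The integrals over the horocycles tend to zero, because $|\nabla\tau|\le1$ and the horocycles shrink.
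\end{proof}

\begin{proof}[Proof of Area Lemma~\ref{l-area}]
Substitute $\zeta=\chi t^2$ into \eqref{eq-green} and drop the term with $\nu$. We get
\[
\int\chi t^2\left(3|\nabla\tau|^2-2\right)dA\le\int t^2|\nabla\chi|\,dA.
\]
By \eqref{eq-dome} we have $3|\nabla\tau|^2-2=1-3\kappa^2\ge1-3\kappa$. Hence
\[
\int\chi t^2dA\le3\int_P\chi\,da+\int t^2|\nabla\chi|\,dA.
\]
Take $\chi=1$ for the first assertion. For the second one use $|\nabla\chi|\le h|\nabla_{\!P}\chi|\le\chi/2$.
\end{proof}

\subsection{Comparison of energies}

\begin{proof}[Proof of Energy Comparison Lemma~\ref{l-comparison}]
Take a Delaunay triangle $T$ and place the origin at its circumcenter. Let $g$ be the constant Euclidean gradient of $I\varphi$ on $T$, and let $g^\perp$ be its rotation through $\pi/2$. The Dirichlet energy is conformally invariant, so it can be computed on the hemisphere. There the squared gradient is $|g|^2-(g\cdot p)^2/R^2$ and the area element is $(R/t)\,da$. Since $R^2=t^2+|p|^2$, we get
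\[
\int_T|\nabla I\varphi|^2dA=\int_T\frac{t^2|g|^2+(g^\perp\cdot p)^2}{Rt}\,da
=\int_T\left(2\kappa|g|^2-\operatorname{div}Y\right)da,
\qquad Y:=\frac tR(g^\perp\cdot p)\,g^\perp.
\]
Here we used $\nabla_{\!P}t=-p/t$.

Let us compute the flux of $Y$ through a side $ij$ of length $\ell$ with opposite angle $\alpha$. Let $n$ be the outward unit normal and $e$ a unit vector along the side. Then $p=R\cos\alpha\cdot n+xe$ with $|x|\le\ell/2$. The height $t=\sqrt{\ell^2/4-x^2}$ is even in $x$, and $\int t\,dx=\pi\ell^2/8$. Also $(g^\perp\cdot n)^2=(\varphi_i-\varphi_j)^2/\ell^2$. So the flux equals $\frac\pi8\cos\alpha\,(\varphi_i-\varphi_j)^2$. Summing over the triangles, we obtain
\[
\int|\nabla I\varphi|^2dA=2\int_P\kappa|\nabla_{\!P}I\varphi|^2da-\frac\pi8\sum_{ij}(\cos\alpha+\cos\beta)(\varphi_i-\varphi_j)^2.
\]
It remains to use $\kappa\le1$ and $\cos\alpha+\cos\beta\ge0$.
\end{proof}

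\subsection{Discrete conformal deformations}

Identify the universal cover of $X$ with the upper sheet of the hyperboloid $\langle x,x\rangle=-1$ in $\R^{2,1}$. To each lift $i$ of a cusp one can attach equivariantly a light-like vector $v_i$ so that each Delaunay edge $ij$ of $P$ has the length
\[
\lambda_{ij}:=\sqrt{-2\langle v_i,v_j\rangle}.
\]
We use this notation for any two lifted cusps, and regard functions on $V$ as functions of lifted cusps. The following known result is based on the construction of D.~Epstein--R.~Penner \cite{EP,Pe}; see \cite{GLSW,Sp}. Formula~\eqref{eq-variation} goes back to \cite{Luo}.

\begin{deformation}\label{th-deformation}
For each $u\colon V\to\R$ there is an ideal triangulation of $X$ such that the Euclidean triangles with sides $e^{(u_i+u_j)/2}\lambda_{ij}$ exist and form a Delaunay triangulation of a polyhedral surface $P_u$. Finitely many triangulations suffice for all $u$. We have $X(P_u)=X$ and $P_0=P$, and each discrete conformal map with domain $P$ is of the form $P\to P_u$. The curvature $K_u$ of $P_u$ is a $C^1$ function of $u$, and for each $\varphi\colon V\to\R$
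\begin{equation}\label{eq-variation}
\sum_{v\in V}\varphi_v\,dK_u(v)=\sum_{ij}c_{ij}(du_i-du_j)(\varphi_i-\varphi_j),
\end{equation}
where the edges and the weights are those of $P_u$.
\end{deformation}

Put $w:=e^{-u}$ and denote by $t_u$ the height for $P_u$. A Delaunay triangle of $P_u$ is isometric to the affine triangle in $\R^{2,1}$ spanned by its three vectors $v_i/w_i$. It is identified with an ideal triangle by the central projection. At the point with barycentric coordinates $\beta_i$ we have $t_u^2=\sum_{i<j}\beta_i\beta_j\ell_{ij}^2$. For a point $x=\sum a_iv_i$ of the ideal triangle we have $\sum_{i<j}a_ia_j\lambda_{ij}^2=1$. Therefore
\begin{equation}\label{eq-height}
\frac1{t_u(x)}=\sum a_iw_i,\qquad \beta_i=a_iw_i\,t_u(x).
\end{equation}
The next lemma is the convexity property of \cite{EP}.

\begin{concavity}\label{l-concavity}
The number $1/t_u(x)$ is the maximum of $\sum a_iw_i$ over all finite representations $x=\sum a_iv_i$ with $a_i\ge0$.
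\end{concavity}

\begin{proof}
Extend $1/t_u$ to the interior of the light cone as a homogeneous function of degree $1$. By \eqref{eq-height} it is linear over each Delaunay triangle. It is concave across each edge, by the normal derivative found in the proof of Green Identity~\ref{l-green} and the inequality $\cos\alpha+\cos\beta\ge0$. Thus it is concave, hence superadditive. Approximating each $v_i$ by time-like vectors lying over an adjacent triangle, we get $1/t_u(x)\ge\sum a_iw_i$. Equality is attained by \eqref{eq-height}.
\end{proof}

\begin{distancelemma}\label{l-distance}
For a point $x$ of the hyperboloid and lifted cusps $i\ne j$, the distances in $P$ between their projections satisfy
\[
\dist(x,i)\le\frac\pi2\sqrt{-2\langle x,v_i\rangle\,t(x)},\qquad \dist(i,j)\le\frac\pi2\lambda_{ij}.
\]
\end{distancelemma}

\begin{proof}
Put $b:=-2\langle x,v_i\rangle$. The geodesic ray from $x$ to $i$ is $x(r)=e^{-r}x+(2\sinh r/b)v_i$. By Concavity Lemma~\ref{l-concavity} we have $1/t(x(r))\ge e^{-r}/t(x)+2\sinh r/b$. By \eqref{eq-dome} and the substitution $z=e^r-1$, the length of the ray in $P$ is at most
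\[
\int_0^\infty t(x(r))\,dr\le\int_0^\infty\frac{dz}{1/t(x)+z^2/b}=\frac\pi2\sqrt{b\,t(x)}.
\]
Apply this to $x=(e^rv_j+e^{-r}v_i)/\lambda_{ij}$. Then $b=e^r\lambda_{ij}$ and $t(x)\le e^{-r}\lambda_{ij}$. Letting $r\to\infty$ we get the second inequality.
\end{proof}

\subsection{The energy along a path}\label{ssec-path}

Let the assumptions of Theorem~\ref{th-distortion} hold, and write $P'=P_u$. We join $P$ to $P'$ by the path which is linear in $w=e^{-u}$. For $0\le s\le1$ put
\[
w^s:=1-s+sw,\qquad u^s:=-\ln w^s.
\]
Denote by $t_s$, $I_s$, $c^s_{ij}$, $\ell^s_{ij}$ the height, the piecewise affine extension, the weights, and the edge lengths for the surface $P_{u^s}$. The segment $[0,1]$ splits into finitely many segments, on each of which one triangulation is Delaunay. By Concavity Lemma~\ref{l-concavity},
\begin{equation}\label{eq-sandwich}
\max\left\{\frac{1-s}t,\frac s{t'}\right\}\le\frac1{t_s}\le\frac{1-s}t+\frac s{t'}.
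\end{equation}
Put $Q:=t^2+t'^2$. Area Lemma~\ref{l-area} gives $\int Q\,dA\le6$. By \eqref{eq-sandwich} we have $t_s^2\le4Q$, so $\Area(P_{u^s})\le24$.

We have no bound for $u$. The advantage of this path is that its velocity is expressed through a bounded function. Put
\[
\sigma:=\frac1{1+w},\qquad m^s:=\sigma w^s=s+(1-2s)\sigma,\qquad
g_s(y):=\frac{2y-1}{s+(1-2s)y}.
\]
Then $0<\sigma,m^s<1$, and a direct computation gives
\begin{equation}\label{eq-velocity}
\frac{\partial u^s}{\partial s}=g_s(\sigma),\qquad
g_s(\sigma_i)-g_s(\sigma_j)=\frac{\sigma_i-\sigma_j}{m^s_im^s_j}.
\end{equation}
Differentiating \eqref{eq-height} at a fixed point of $X$, we get for all but finitely many $s$
\begin{equation}\label{eq-dt}
\frac{\partial\ln t_s}{\partial s}=I_s\,g_s(\sigma).
\end{equation}

Fix a $(1/\rho)$-Lipschitz function $\chi\colon P\to[0,1]$ which equals $1$ on the closed $\rho$-neighborhood of $Z$ and vanishes outside its $2\rho$-neighborhood. Put $\psi:=\chi\sigma\colon V\to[0,1]$. The following lemma is an inequality of Caccioppoli type.

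\begin{caccioppoli}\label{l-energy}
We have $\displaystyle\int_0^1\sum_{ij}c^s_{ij}(\psi_i-\psi_j)^2\,ds\le M+\Const/\rho^2$.
\end{caccioppoli}

\begin{proof}
Integrate \eqref{eq-variation} along the path with $\varphi=\chi^2\sigma$. Use \eqref{eq-velocity} and the identity
\[
(\sigma_i-\sigma_j)(\chi_i^2\sigma_i-\chi_j^2\sigma_j)=(\psi_i-\psi_j)^2-\sigma_i\sigma_j(\chi_i-\chi_j)^2.
\]
We obtain
\[
\int_0^1\sum_{ij}c^s_{ij}\frac{(\psi_i-\psi_j)^2}{m^s_im^s_j}\,ds
=\sum_{v\in V}\chi_v^2\sigma_v\left(K'(v)-K(v)\right)
+\int_0^1\sum_{ij}c^s_{ij}\frac{(\chi_i-\chi_j)^2}{w^s_iw^s_j}\,ds.
\]
The first sum on the right is at most $M$. By Distance Lemma~\ref{l-distance},
\[
\frac{(\chi_i-\chi_j)^2}{w^s_iw^s_j}\le\frac{\pi^2}{4\rho^2}\cdot\frac{\lambda_{ij}^2}{w^s_iw^s_j}=\frac{\pi^2}{4\rho^2}(\ell^s_{ij})^2.
\]
Since $\sum c^s_{ij}(\ell^s_{ij})^2=2\,\Area(P_{u^s})\le48$ and $m^s<1$, the lemma follows.
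\end{proof}

\subsection{Scale Factor Lemma}

\begin{proof}[Proof of Scale Factor Lemma~\ref{l-scale}]
For $D\ge2^{-8}$ the lemma follows from $|\nabla\omega|\le2$ and $\int tt'dA\le3$. So assume that $\varepsilon:=D^{1/8}<1/2$. Note that $h/\rho\le\varepsilon^4$. We split $\omega$ into a part of controlled energy and a part which is small near $Z$:
\[
\omega_1:=\int_\varepsilon^{1-\varepsilon}I_s\,g_s(\psi)\,ds,\qquad \omega_2:=\omega-\omega_1.
\]
Both are bounded Lipschitz functions on $X$.

\emph{Step 1: the energy of $\omega_1$.} For $\varepsilon\le s\le1-\varepsilon$ the function $g_s$ is $\varepsilon^{-2}$-Lipschitz on $[0,1]$. Apply the Schwarz inequality, Energy Comparison Lemma~\ref{l-comparison} to each surface $P_{u^s}$, and Energy Bound Lemma~\ref{l-energy}. We get
\begin{equation}\label{eq-omega1}
h^2\int|\nabla\omega_1|^2dA\le\frac{2h^2}{\varepsilon^4}\left(M+\frac{\Const}{\rho^2}\right)\le\Const\cdot\frac D{\varepsilon^4}=\Const\cdot\varepsilon^4.
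\end{equation}

\emph{Step 2: the size of $\omega_2$.} Let us prove that
\begin{equation}\label{eq-omega2}
tt'|\omega_2|\le5\varepsilon Q\qquad\text{at each point $x$ with }\chi(x)=1.
\end{equation}
By \eqref{eq-dt},
\[
\omega_2=\ln\frac{t_\varepsilon}t+\ln\frac{t'}{t_{1-\varepsilon}}
+\int_\varepsilon^{1-\varepsilon}I_s\left(g_s(\sigma)-g_s(\psi)\right)ds.
\]
By \eqref{eq-sandwich} the ratio $t/t_\varepsilon$ lies between $1-\varepsilon$ and $1+\varepsilon e^{-\omega}$. The ratio $t'/t_{1-\varepsilon}$ lies between $1-\varepsilon$ and $1+\varepsilon e^{\omega}$. So the two logarithms contribute at most $4\varepsilon+2\varepsilon\cosh\omega\le6\varepsilon\cosh\omega$.

To estimate the integrand, write $x=\sum a_iv_i$, where $i$ runs over the vertices of the Delaunay triangle of $P_{u^s}$ containing $x$. Use \eqref{eq-height}, the inequality $w^s\sigma<1$, the bound $t_s\le t/\varepsilon$ from \eqref{eq-sandwich}, and $\chi(x)=1$:
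\[
\left|I_s\left(g_s(\sigma)-g_s(\psi)\right)(x)\right|
\le\frac{t_s}{\varepsilon^2}\sum a_iw^s_i\sigma_i(1-\chi_i)
\le\frac h{\varepsilon^3\rho}\sum a_i\,\dist(x,i).
\]
We have $\sum a_i\le1/t(x)$ by Concavity Lemma~\ref{l-concavity}, and $\sum a_i\cdot(-2\langle x,v_i\rangle)=-2\langle x,x\rangle=2$. By Distance Lemma~\ref{l-distance} and the Schwarz inequality, $\sum a_i\dist(x,i)\le\pi/\sqrt2<3$. Thus the integrand is at most $3\varepsilon$ in absolute value, and $|\omega_2|\le9\varepsilon\cosh\omega$. Since $tt'\cosh\omega=Q/2$, we get \eqref{eq-omega2}.

\emph{Step 3: integration by parts.} Take a $(1/\rho)$-Lipschitz function $\eta\colon P\to[0,1]$ which equals $1$ on $Z$ and is supported in the set $\{\chi=1\}$. Then $|\nabla\eta|\le h/\rho\le1$, so $|\nabla(\eta tt')|\le3tt'$. Put $\zeta:=\eta tt'\omega_2$. We have
\begin{equation}\label{eq-three}
\int\eta tt'|\nabla\omega|^2dA
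=\int\eta tt'\,\nabla\omega\cdot\nabla\omega_1\,dA
-\int\omega_2\nabla\omega\cdot\nabla(\eta tt')\,dA
+\int\nabla\zeta\cdot(\nabla\tau'-\nabla\tau)\,dA.
\end{equation}
Since $t\le h$, $|\nabla\omega|\le2$, and $\int t'^2dA\le3$, the first term on the right is at most $\Const\cdot\varepsilon^2$ by the Schwarz inequality and \eqref{eq-omega1}. The second one is at most $30\varepsilon\int Q\,dA$ by \eqref{eq-omega2}.

For the third term, first substitute $Q$ into Green Identity~\ref{l-green}. Since $|\nabla Q|\le2Q$, we get $\int Q\,d\nu\le4\int Q\,dA$. Next substitute $\zeta$, which satisfies $|\zeta|\le5\varepsilon Q$ by \eqref{eq-omega2}. We get
\[
\left|\int\nabla\zeta\cdot\nabla\tau\,dA\right|\le2\int|\zeta|\,dA+\int|\zeta|\,d\nu\le30\varepsilon\int Q\,dA.
\]
The same argument for the surface $P'$ gives the same bound with $\tau'$ in place of $\tau$. Since $\int Q\,dA\le6$, the right-hand side of \eqref{eq-three} is at most $\Const\cdot\varepsilon$, as required.
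\end{proof}

This completes the proof of Distortion Theorem~\ref{th-distortion}.

\section{Convergence}\label{sec-convergence}

In this section we prove Theorems~\ref{th-convergence} and~\ref{th-riemann}. We do not know in advance that the surfaces $P'_n$ have small mesh. This will follow from equicontinuity.

\subsection{Equicontinuity}

\begin{lengthlemma}\label{l-length}
Let $F\colon P\to P'$ be discrete conformal. Let $d\colon P\to[0,\infty)$ be a $1$-Lipschitz function such that $\Area\{d\le r\}\le\Lambda r^2$ for all $r>0$. Then for each $r_0\ge h$ and each integer $N\ge1$ there is $r\in[r_0,2^Nr_0]$ such that
\[
\mathrm{Length}\,F(\{d=r\})\le\Const\cdot\sqrt{\Lambda\,\Area(P')/N}.
\]
\end{lengthlemma}

\begin{proof}
By Area Lemma~\ref{l-area} for $P'$, there is $r_1\in\{r_0,2r_0,\dots,2^{N-1}r_0\}$ such that the set $Y:=\{r_1\le d<2r_1\}$ satisfies $\int_Yt'^2dA\le3\,\Area(P')/N$. Apply Area Lemma~\ref{l-area} for $P$ to the function $\chi:=\exp(-\max\{d-2r_1,0\}/2h)$. Since $r_1\ge h$, we get $\int_Yt^2dA\le\Const\cdot\Lambda r_1^2$. By the coarea formula and Pointwise Lemma~\ref{l-pointwise},
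\[
\int_{r_1}^{2r_1}\mathrm{Length}\,F(\{d=r\})\,dr\le\int_Y|dF|\,da\le\int_Ytt'dA\le\Const\cdot r_1\sqrt{\Lambda\,\Area(P')/N}.\qedhere
\]
\end{proof}

We need some elementary facts on the surfaces $P'$ of Theorem~\ref{th-uniformization}.

In genus $0$ the polyhedron contains the center of the sphere. So the center lies in each dihedral angle. The circumcenters of the faces are the projections of the center. Hence the signed distances from an edge to the two adjacent circumcenters have a nonnegative sum, that is, the faces form a Delaunay decomposition of $P'$.

In genus at least $2$ place the universal cover of $H$ on the hyperboloid. Then the triangles of the chord surface are the affine triangles spanned by the vertices of the hyperbolic ones. On a triangle with Euclidean circumradius $R$ the central projection $P'\to H$ multiplies lengths by $1+O(R^2)$, and areas by
\begin{equation}\label{eq-projection}
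(1+R^2)^{1/2}(1+t'^2)^{-3/2}\ge(1+R^2)^{-1}.
\end{equation}
The hyperbolic triangle and the Euclidean one have the same central angles at the circumcenter. Cutting them into six signed right triangles, we see that $K'(v)$ equals minus the area of the hyperbolic Voronoi cell of $v$.

Thus $K'\ge0$ in genus $0$ and $K'\le0$ otherwise. By the Gauss--Bonnet formula, $\sum|K'(v)|$ depends only on the genus.

\begin{disklemma}\label{l-disk}
Let $P'$ be as in Theorem~\ref{th-uniformization}, and let $U\subset P'$ be a closed topological disk with boundary of length $L$. In positive genus $U$ has diameter at most $L$. In genus $0$, if $L<10^{-3}$ and $U$ contains at most one marked vertex, then $U$ has diameter at most $200L$ as a subset of $\R^3$.
\end{disklemma}

\begin{proof}
Fix $x\in\partial U$. In positive genus lift $U$ to the universal cover. The cover has nonpositive curvature, so each geodesic extends to a distance minimizing ray. The ray from $x$ through a point $q\in U$ meets $\partial U$ at $q$ or beyond it. Thus $\dist(x,q)\le L/2$.

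In genus $0$ let $B\subset\R^3$ be the closed ball of radius $L$ centered at $x$. It contains $\partial U$. If a segment joining two points of $P'$ misses $B$, then it lies in an open half-space missing $B$. The intersection of $P'$ with a half-space is connected. So the two points are on the same side of $\partial U$.

The marked triangle has altitude $3/2$. Hence there are marked vertices $a,b$ such that $x$ is at distance at least $1/2$ from the line $ab$. They are on the same side of $\partial U$, so they are outside $U$. Take $q\in P'$ with $|q-x|\ge100L$. If both segments $qa$ and $qb$ meet $B$, then $a$ and $b$ are within $0.02$ of the line $qx$. Since $|a-b|=\sqrt3$ and $|x-a|\le2$, the point $x$ is then within $0.1$ of the line $ab$, a contradiction. So one of the segments misses $B$, and $q\notin U$.
\end{proof}

\subsection{Convergence Theorem}

\begin{proof}[Proof of Convergence Theorem~\ref{th-convergence}]
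Denote $G_n:=F_n\phi_n\colon S\to P_n'$ and $A_n:=\Area(P_n')$.

\emph{Step 1: equicontinuity.} Choose a smooth metric on $S$ which is bi-Lipschitz equivalent to the given one. For $z\in S$ let $d$ be a small fixed multiple of the distance from $z$ in that metric, transferred to $P_n$ by $\phi_n$. By (L) it satisfies the assumptions of Length Lemma~\ref{l-length} with $\Lambda$ independent of $z$ and $n$. Its low sublevel sets are disks, and in genus $0$ they contain at most one marked vertex for large $n$.

Choose $N$ large, then $r_0$ small, and then $n$ so large that $h_n\le r_0$. Apply Length Lemma~\ref{l-length} and Disk Lemma~\ref{l-disk}. We conclude that for each $\epsilon>0$ there is $r>0$ such that, for all large $n$, the $G_n$-image of each ball of radius $r$ has diameter at most $\epsilon\sqrt{A_n}$. In genus $0$ the diameter is taken in $\R^3$, and $A_n\le4\pi$.

\emph{Step 2: the targets are close to smooth surfaces.} Each point of $P_n$ is within $h_n$ of a vertex. By Step 1 each point of $P_n'$ is within $o(\sqrt{A_n})$ of a vertex.

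In genus $0$ this implies that the polyhedron contains the ball of radius $1-o(1)$ about the origin. So the central projection onto the sphere has bi-Lipschitz constant tending to $1$.

In genus at least $2$ the mesh $h_n'$ of $P_n'$ satisfies $h_n'^2=o(A_n)$. By \eqref{eq-projection} we have $A_n\le(1+h_n'^2)\Area(H_n)$, and the area of the hyperbolic surface $H_n$ depends only on the genus. Hence $A_n$ is bounded and $h_n'\to0$. So the central projection $P_n'\to H_n$ has bi-Lipschitz constant tending to $1$.

In genus $1$ put $H_n:=P_n'$, and in genus $0$ let $H_n$ be the sphere.

\emph{Step 3: a subsequential limit.} By Steps 1 and 2 and the compactness of $S$, the diameters of the surfaces $H_n$ are bounded. Closed surfaces of given genus, constant curvature, and area, with bounded diameter, form a compact family. For tori this is elementary, and for hyperbolic surfaces it follows from the collar lemma and \cite{Mu}. So each subsequence has a further subsequence with orientation preserving homeomorphisms $\pi_n\colon P_n'\to H$ onto one such surface $H$, whose bi-Lipschitz constants tend to $1$. In genus $0$ take the central projections. By Step 1 and the Arzel\`a--Ascoli theorem we may assume that $\pi_nG_n$ converges uniformly to a map $G\colon S\to H$.

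\emph{Step 4: the limit is conformal.} The areas of $P_n$ and $P_n'$ are bounded. So Distortion Theorem~\ref{th-distortion} applies after scaling by a fixed factor. By (M) and the bound on $\sum|K'(v)|$ we get $\int|\bar\partial F_n|\,da\to0$. By Lemmas~\ref{l-pointwise} and~\ref{l-area} the integrals $\int|dF_n|\,da$ are bounded. The bi-Lipschitz constants of $\phi_n$ and $\pi_n$ tend to $1$, hence
\[
\int_S|\bar\partial(\pi_nG_n)|\le2\int_{P_n}\left(|\bar\partial F_n|+o(1)|dF_n|\right)da\to0.
\]
By the Weyl lemma in local conformal coordinates, $G$ is holomorphic outside the conical points of $S$. These points are removable, because $G$ is continuous. As a uniform limit of orientation preserving homeomorphisms, $G$ has degree $1$. So it is biholomorphic. In genus $0$ it takes the marked points to the vertices of the fixed triangle.

Thus the pullback of the metric of $H$ under $G$ is the uniformizing metric of $S$, and the assertions hold along the chosen subsequence. The limit does not depend on the subsequence, so they hold for the whole sequence.
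\end{proof}

\subsection{Plane domains}

\begin{proof}[Proof of Riemann Map Theorem~\ref{th-riemann}]
Let $\mathbb D$ be the unit disk. By the Rad\'o theorem \cite[Theorem~2.11]{Po}, suitably normalized Riemann maps $k_n\colon\Cl\mathbb D\to\Cl\Omega_n$ converge uniformly to a Riemann map $k\colon\Cl\mathbb D\to\Cl\Omega$.

Let us prove that the maps $F_nk_n$ are equicontinuous at each point $y\in\Cl\mathbb D$. Put $z:=k(y)$. The marked points cut $\partial\Omega$ into three closed arcs with no common point. So there is $r_*>0$ such that, for large $n$, the closed disk of radius $r_*$ about $z$ misses one of the three arcs of $\partial\Omega_n$, which we call $\gamma_n$.

Apply Length Lemma~\ref{l-length} to the double of $\Omega_n$, with $d$ the Euclidean distance to $z$ and $\Lambda=2\pi$. Given a small $L>0$, we find $r_0>0$ with the following property. For each large $n$ there is $r\in[r_0,r_*]$ such that the $F_n$-image of $\Omega_n\cap\{d=r\}$ has length less than $L$. Choose a disk $Y$ about $y$ such that $k_n(Y\cap\mathbb D)\subset\{d<r_0\}$ for large $n$. Let $W$ be the component of $\Omega_n\cap\{d<r\}$ containing $k_n(Y\cap\mathbb D)$.

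If the circle $\{d=r\}$ lies in $\Omega_n$, then $F_n(W)$ is bounded by a loop of length less than $L$. Otherwise some arc of the circle is a crosscut of $\Omega_n$ separating $W$ from $\gamma_n$. Its image is a crosscut of $\Delta$ of length less than $L$. One of the two parts into which it cuts $\Delta$ has diameter at most $\Const\cdot L$. That part cannot contain the whole side $F_n(\gamma_n)$, so it contains $F_n(W)$. In both cases $F_nk_n(Y\cap\mathbb D)$ has diameter at most $\Const\cdot L$. This proves the equicontinuity.

Let $\Phi\colon\Cl\mathbb D\to\Delta$ be the uniform limit of a subsequence of $F_nk_n$. Take a compact set $Z\subset\Omega$. For a small $\rho$ and large $n$ its closed $2\rho$-neighborhood lies inside $\Omega_n$. There both curvatures vanish, so $M=0$. Distortion Theorem~\ref{th-distortion}, applied after a fixed scaling, gives $\int_Z|\bar\partial F_n|\,da\to0$. Hence $\Phi$ is holomorphic in $\mathbb D$.

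Further, $\Phi$ maps $\partial\mathbb D$ to $\partial\Delta$ with degree $1$. By the argument principle it is a conformal bijection of $\mathbb D$ onto the interior of $\Delta$. It takes the $k$-preimages of the marked points to the corners. Thus $\Phi=fk$, and the whole sequence $F_nk_n$ converges uniformly to $fk$. Together with the uniform convergence $k_n\to k$, this proves the theorem.
\end{proof}

\section{Applications and open problems}\label{sec-applications}

\subsection{Application to geodesic triangulations}

We check that triangles of any shape are admissible in Convergence Theorem~\ref{th-convergence}. The following comparison is standard for triangles with angles bounded below. We give a proof which covers thin ones. In this subsection implied constants depend only on $S$.

\begin{trianglelemma}\label{l-triangle}
Let $T$ be a nondegenerate geodesic triangle of sufficiently small diameter $\delta$ on a smooth closed Riemannian surface $S$. Then there is a $(1+O(\delta^2))$-bi-Lipschitz map of $T$ onto the Euclidean triangle with the same sides, which is isometric on each side. The corresponding angles differ by $O(\Area(T))$.
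\end{trianglelemma}

\begin{proof}
Take normal coordinates at a vertex. They distort lengths by $1+O(\delta^2)$. Let $x(s)$, $0\le s\le a$, be the opposite side parametrized by arclength. Then $T$ is the union of the segments $[0,x(s)]$.

In normal coordinates the squared length of a vector $v$ at $x$ is $|v|^2+O(|x\wedge v|^2)$. The Christoffel symbols satisfy $\Gamma_x=O(|x|)$ and $\Gamma_x(x,x)=0$. Hence for $J(s):=|x\wedge x'|$ we have
\[
|x''|=O(J),\qquad |x'|^2=1+O(J^2),\qquad |J'|=O(\delta J).
\]
So $J(s)$ is comparable to the constant $J:=J(0)>0$, and $\Area(T)$ is comparable to $aJ$.

Let $z(s)$ be the affine function with $z(0)=x(0)$ and $z(a)=x(a)$. Then $|x-z|=O(a^2J)$ and $|x'-z'|=O(aJ)$. The differential of the map $rx(s)\mapsto rz(s)$ takes $x,x'$ to $z,z'$. So it differs from the identity by at most
\[
\frac{|x-z|\,|x'|+|x'-z'|\,|x|}{J(s)}=O(\delta^2).
\]
This map takes $T$ onto the straight triangle with vertices $0,x(0),x(a)$. Its area is also comparable to $aJ$.

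The two sides of the straight triangle at $0$ have the required lengths $b$ and $c$. The number $|z'|^2$ is the mean of $|x'|^2$ minus the mean of $|x'-z'|^2$, so it equals $1+O(J^2)$. Thus the square of the third side is $a^2+O(a^2J^2)$. To give this side the length $a$, we keep $b$ and $c$ and change the scalar product $x(0)\cdot x(a)$ by $O(\Area(T)^2)$. The corresponding linear map changes squared lengths by a relative amount $O(\Area(T)^2)\cdot bc/\Area(T)^2=O(\delta^2)$. It changes the angle $\theta$ at $0$ by $O(\Area(T)^2)/(bc\sin\theta)=O(\Area(T))$.

The composition of the two maps is isometric on the sides. The estimate for the other two angles follows by taking normal coordinates at the other vertices.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-geodesic}]
The maps from Triangle Lemma~\ref{l-triangle} agree on common sides. Together they give the homeomorphisms required in (L). The mesh is at most the largest edge length. The angles at each vertex of $S$ sum to $2\pi$, so $\sum_v|K_n(v)|=O(\Area(S))$. This gives (M).
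\end{proof}

\subsection{The role of curvature}

Small mesh alone does not make a discrete conformal map nearly conformal.

\begin{example}
Let $P$ be a polyhedral torus which is not flat, and let $F\colon P\to P'$ be its discrete uniformization. The map $F$ is piecewise projective and is not a similarity, so $\int|\bar\partial F|\,da>0$. Pass to the $k\times k$ covers of both tori and scale them by $1/k$. The mesh becomes $h/k$ and tends to zero, while the areas and the integral do not change. The product $h^2M$ does not change either. Thus the term $h^2M$ cannot be omitted from Distortion Theorem~\ref{th-distortion}.
\end{example}

\subsection{Open problems}

\begin{problem}
Find the best exponent in Distortion Theorem~\ref{th-distortion}. We made no attempt to optimize $1/32$.
\end{problem}

\begin{problem}
Find the rate of the uniform convergence in Corollary~\ref{cor-geodesic}. For which triangulations do the factors $u_i$ converge uniformly as well?
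\end{problem}

\begin{problem}
Extend Distortion Theorem~\ref{th-distortion} to inversive distance circle packings, where each vertex carries a circle and Delaunay triangulations are replaced by weighted ones.
\end{problem}

\end{document}
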